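\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\E}{\mathbb E}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\pf}{\noindent Proof. \quad}
\newcommand{\epf}{\hfill $\square$ \medskip}

\begin{document}

\noindent
{\bf Asymptotic form of the density profile for Gaussian $\beta$ ensembles
with an arbitrary external source}

{\small
\begin{quote}
We obtain the complete pointwise asymptotic expansion of the eigenvalue density for the
Gaussian $\beta$ ensemble with a source, or equivalently for Dyson's Brownian motion with
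deterministic initial data. It holds for every real $\beta>0$, gives all the oscillatory
terms with explicit amplitudes and phases, and is uniform over all polynomially bounded sources.
It remains valid to within a polylogarithmic number of level spacings of edges and cusps, and
down to polylogarithmic multiples of the microscopic time. The proof makes the replica method
rigorous. The mean of the $n$th power of the characteristic polynomial is a
$(p+q)$-fold integral whenever $n=p-q\beta/2$, and for irrational $\beta$ these indices
accumulate at $n=0$. As consequences we locate the delta functions of the smoothed
density at edges and cusps, and find the rate at which the oscillations of the density decay
under Dyson's Brownian motion.
\end{quote}
}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
To leading order the eigenvalue density of a large Gaussian random matrix is the semi-circle
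$\rho_{\rm W}(\lambda)=\frac2\pi\sqrt{1-\lambda^2}$. If a fixed matrix, the source, is added, it becomes
the free convolution of the semi-circle with the spectrum of the source \cite{Pa72,Bi97}.
Corrections to these laws are of two kinds. Those of the first kind survive integration against a
smooth test function. With no source, and Dyson index $\beta$, they begin with \cite{Jo98}
\begin{equation}\label{smooth}
\frac1N\Big(\frac1\beta-\frac12\Big)\Big(\frac12\delta(\lambda-1)+\frac12\delta(\lambda+1)
-\frac{\chi_{|\lambda|<1}}{\pi\sqrt{1-\lambda^2}}\Big).
\end{equation}
Those of the second kind oscillate on the scale of the level spacing, and are invisible at every
order of the smoothed expansion. For $\beta=1,2,4$ they have size $N^{-2}$, $N^{-1}$, $N^{-1/2}$
respectively \cite{KB02,GFF05,FFG06}. Forrester, Frankel and Garoni \cite{FFG06} asked how the
pointwise expansion joins on to the edge, and how it accounts for the delta functions in
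(\ref{smooth}). Desrosiers and Forrester \cite{DF06} then found the leading oscillations for all
even $\beta$. These works rely on formulas available only at special $\beta$, and none of them
includes a source.

Here we treat all real $\beta>0$ and an arbitrary source, to all orders. Let $\rho$ be the exact density
and $\sigma$ the free convolution, both of total mass $N$. The expansion is governed by a
single large parameter $R=R(x)$, which is of order $N$ in a macroscopic bulk and of order one on the
microscopic scale at an edge or cusp. It begins
\begin{equation}\label{lead}
\rho=\sigma+\Big(\frac1\beta-\frac12\Big)\frac1\pi\frac{d}{dx}\arg\tau
+2\sigma\sum_{1\le k^2<\beta}\frac{A_k\cos 2\pi k\cN}{R^{2k^2/\beta}}
+O\big(\sigma R^{-2}+\sigma R^{-1-2/\beta}\big),
\end{equation}
where $\tau$ is the derivative of the subordination function of the free convolution, and
\begin{equation}\label{AN}
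A_k=(-1)^k\prod_{j=1}^k\frac{\Gamma(1+2j/\beta)}{\Gamma(1-2(j-1)/\beta)},\qquad
\cN(x)=\int_x^\infty\sigma(y)\,dy-\Big(\frac1\beta-\frac12\Big)\frac{\arg\tau(x)}{\pi}.
\end{equation}
Theorem \ref{main} gives every further term, including the remaining harmonics, with a relative
error smaller than any prescribed power of $1/R$. It assumes only that $R\ge(\log N)^{400}$
and that the source is bounded by a power of $N$.

Our approach originates in the replica method, in which the mean of $\log\det(x-H)$ is sought as the
derivative at $n=0$ of the mean of $\det(x-H)^n$. Kamenev and M\'ezard \cite{KM99} discovered that
the oscillations come from saddle points which break the replica symmetry, and Gangardt and Kamenev
\cite{GK01} carried the idea to general $\beta$ on the circle. These calculations continue an asymptotic
formula from positive integer $n$ to $n=0$. That step is not justified, and its
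difficulties are well known \cite{VZ85,Zi99}. We use instead the indices $n=p-q\beta/2$, which correspond
to $p$ fermionic and $q$ bosonic replicas. Letting $p$ and $q$ grow like a power of $\log N$ places so
many of these indices near the origin that the derivative there follows by interpolation, with a
controlled error. Rational $\beta$ is reached by continuity.

There has been much recent progress at general $\beta$ without a source. We mention the
Fisher--Hartwig formula for the circular ensemble \cite{CMNN26}, the leading large distance form of the
bulk pair correlation \cite{As26}, and the constant term in the mean counting function of the
Airy$_\beta$ process \cite{Ni26}. For expansions on the edge scale see \cite{FRS26}.
With a source, local laws and fixed energy universality are known \cite{HL19,LSY19}, but these do not
resolve the oscillations. We know of no earlier derivation of the oscillatory terms for a general source
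at $\beta=1$ or $4$, nor of a complete expansion with a source at general $\beta$. We do not treat the Laguerre ensembles, or
the innermost edge region in which $R$ stays bounded.

Section 2 fixes the notation and states the expansion. In Section 3 we derive an exact integral at
the indices $n=p-q\beta/2$, and in Section 4 we expand it while its dimension grows. The limit $n\to0$ is
taken in Section 5. Section 6 returns to the questions of \cite{FFG06}, and to the relaxation of Dyson's
Brownian motion.

\section{The Gaussian $\beta$ ensemble with a source}
\subsection{Definitions and known results}
Put $\theta=\beta/2$. Dyson's Brownian motion \cite{Dy62} started at $a_1\le\dots\le a_N$ is the ordered solution of
\begin{equation}\label{dbm}
dX_i=\theta^{-1/2}dB_i+\sum_{j\ne i}\frac{dt}{X_i-X_j},\qquad X(0)=a .
\end{equation}
For every $\theta>0$ there is a unique strong solution, and its drift is integrable in time \cite{CL97}.
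On smooth symmetric functions the generator is
$$
\cL=\frac1{2\theta}\sum_i\partial_{a_i}^2+\sum_{i<j}\frac{\partial_{a_i}-\partial_{a_j}}{a_i-a_j}.
$$
The Gaussian $\beta$ ensemble with source $a$ is $X=X(1)$, and $\rho$ denotes its one-point density.
Other times follow by Brownian scaling. For $\beta=1,2,4$ the $X_i$ are the eigenvalues of
${\rm diag}(a)+G$, where $G$ belongs to the GOE, GUE or GSE with $\E|G_{12}|^2=1$.

Write $P_a(y)=\prod_j(y-a_j)$ and $W_a=P_a'/P_a$. In the upper half plane, $\log P_a$ is the sum of the
principal logarithms, and powers of $P_a$ are defined through it. We shall study
$$
\Phi(z)=\E\log P_X(z).
$$
The displacement $g=N^{-1}\sum_i(X_i-a_i)$ is Gaussian with variance $1/(\theta N)$, and is independent
of $(X_i-g)_i$. Shifting the contour of integration in $g$ gives
\begin{equation}\label{shift}
\E\,P_X(z)^n=\E\Big[P_X(z+iN^{-1/2})^n\,e^{i\theta\sqrt N g+\theta/2}\Big]\qquad(n\in\mathbb C),
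\end{equation}
and likewise with $\log P_X$ in place of $P_X^n$. These averages therefore continue analytically
across the real axis, and this defines them at real $x$. In particular
\begin{equation}\label{rhoPhi}
\int_x^\infty\rho(y)\,dy=\frac1\pi\im\Phi(x),\qquad \rho(x)=-\frac1\pi\im\Phi'(x).
\end{equation}

We require the following facts, due to Biane \cite{Bi97}. Let
$$
b(t)=\inf\Big\{s\ge0:\ \sum_j|t+is-a_j|^{-2}\le1\Big\}.
$$
This function is continuous. The map $y\mapsto y+W_a(y)$ is a homeomorphism from
$\{\im y\ge b(\re y)\}$ onto the closed upper half plane, conformal in the interior and increasing along the
boundary. Its inverse $\omega(z)$ is the subordination function. The free convolution has density
$\sigma(x)=\pi^{-1}\im\omega(x)$, and $U(z)=\int\log(z-y)\sigma(y)\,dy$ satisfies
\begin{equation}\label{U}
U'(z)=W_a(\omega)=z-\omega,\qquad U(z)=\log P_a(\omega)+\tfrac12(\omega-z)^2 .
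\end{equation}
The Cauchy--Schwarz inequality gives $|U'|\le\sqrt N$.

\subsection{Statement of the expansion}
For real $x$ with $\sigma(x)>0$, put $\omega=\omega(x)$ and
\begin{equation}\label{defs}
S(y)=\log P_a(y)+\tfrac12(y-x)^2,\qquad v=\im\omega=\pi\sigma,\qquad
\tau=\omega'(x)=\frac1{S''(\omega)},\qquad R=\frac{4v^2}{|\tau|}.
\end{equation}
Then $S'(\omega)=0$ and $S(\omega)=U(x)$. We will see that $\re\tau>0$, and we use the principal
branch of $\log\tau$. With $\epsilon$ a formal parameter, set
$$
V(\eta)=\sum_{l\ge3}\epsilon^{l-2}\frac{S^{(l)}(\omega)\tau^{l/2}}{l!}\eta^l,\qquad
\chi(\eta,\eta')=\frac{\sqrt\tau\,\eta-\sqrt{\bar\tau}\,\eta'}{2iv},
$$
and let $\bar V$ be the series with the conjugate coefficients. For integers $n\ge k\ge0$ define
\begin{equation}\label{B}
\sum_{j\ge0}B_{k,j}(n)\,\epsilon^{2j}=\Big\langle\prod_{r=1}^{n-k}e^{V(\eta_r)}
\prod_{s=1}^ke^{\bar V(\eta_s')}\prod_{r,s}\big(1+\epsilon\chi(\eta_r,\eta_s')\big)^{2/\theta}\Big\rangle .
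\end{equation}
Here $(\eta_r)$ and $(\eta_s')$ are independent families on the imaginary axis, each with p.d.f.\
proportional to $\prod e^{\eta_r^2/2}\prod_{r<r'}|\eta_r-\eta_{r'}|^{2/\theta}$. Odd powers of
$\epsilon$ vanish by symmetry, and $B_{k,0}=1$. Lemma \ref{bounds} shows that $B_{k,j}(n)$ is a polynomial in $n$,
which defines it near $n=0$. It also shows that $B_{k,j}$ is $O(R^{-j})$ there, with $x$-derivative
$O(\sigma R^{-j-1})$.

\begin{theorem}\label{main}
Fix $\beta>0$, $\kappa\ge1$ and $\nu>0$. For all large $N$, all sources with $\max_j|a_j|\le N^\kappa$, and all
real $x$ with $\sigma(x)>0$ and $R(x)\ge(\log N)^{400}$, we have
\begin{align}
\Phi(x)={}&U(x)-\Big(\frac1\beta-\frac12\Big)\log\tau+\sum_{1\le j<\nu}\partial_nB_{0,j}(0)\nonumber\\
&-\sum_{\substack{k\ge1,\ j\ge0\\ 2k^2/\beta+j<\nu}}\frac{A_k}{k}\,
\frac{e^{-2\pi ik\cN(x)}}{R^{2k^2/\beta}}\,B_{k,j}(0)+\mathcal E(x),\label{mainexp}
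\end{align}
where $|\mathcal E(x)|\le CR^{-\nu}$ and $|\mathcal E'(x)|\le C\sigma R^{-\nu}$. The constant $C$, and the lower bound on $N$,
depend only on $\beta,\kappa,\nu$.
\end{theorem}

By (\ref{rhoPhi}), the imaginary part of (\ref{mainexp}) expands the mean counting function. Term by term
differentiation expands the density, and in particular gives (\ref{lead}). Each coefficient is a finite sum of
Gaussian moments. For example, with $\gamma=2/\beta$, the rule (\ref{rule}) below yields
\begin{equation}\label{B01}
\partial_nB_{0,1}(0)=\frac1{24}\Big((3-5\gamma+3\gamma^2)S^{(4)}(\omega)\tau^2
-(5-9\gamma+5\gamma^2)S'''(\omega)^2\tau^3\Big).
\end{equation}
No attempt has been made to optimize the exponent $400$.

\section{Powers of the characteristic polynomial -- general formulas}
\subsection{A deformed Calogero operator}
Fix integers $p,q\ge0$. Let $y=(w_1,\dots,w_p,u_1,\dots,u_q)$, and give $y_\alpha$ the mass $m_\alpha=1$ if it is a $w$,
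and $m_\alpha=-\theta$ if it is a $u$. Put
$$
n=p-\theta q,\qquad D=p+q,\qquad M=pq,\qquad \mu(f)=\sum_\alpha m_\alpha f(y_\alpha),\qquad \mu_l=\sum_\alpha m_\alpha y_\alpha^l,
$$
$$
\Pi=\prod_{r,s}(w_r-u_s),\qquad
K_0=\prod_{r<r'}\Big(\frac{w_{r'}-w_r}{i}\Big)^{2/\theta}\prod_{s<s'}(u_{s'}-u_s)^{2\theta},\qquad K=K_0\Pi^{-2}.
$$
The deformed Calogero operator \cite{SV04} is
\begin{equation}\label{H}
\cH=-\sum_\alpha\frac1{2m_\alpha}K^{-1}\partial_\alpha K\partial_\alpha
=-\sum_\alpha\frac{\partial_\alpha^2}{2m_\alpha}
-\frac1\theta\sum_{\alpha<\alpha'}\frac{m_{\alpha'}\partial_\alpha-m_\alpha\partial_{\alpha'}}{y_\alpha-y_{\alpha'}} .
\end{equation}
Let $\cH_0$ be the same operator with $K_0$ in place of $K$, that is, with the mixed pairs $(w_r,u_s)$ omitted.

The link with (\ref{dbm}) is a known type of duality (cf.\ \cite{De09,DL15}). Direct differentiation gives
\begin{equation}\label{LlogP}
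\cL\log P_a=-\tfrac12W_a^2+\tfrac12(\theta^{-1}-1)W_a' .
\end{equation}
Also $\sum_j(y-a_j)^{-1}(y'-a_j)^{-1}=-(W_a(y)-W_a(y'))/(y-y')$, and both masses satisfy $m(1-\theta-m)=-\theta$. It follows that
\begin{equation}\label{dual}
\cL F=\cH F,\qquad F=e^{\mu(\log P_a)}=\prod_rP_a(w_r)\prod_sP_a(u_s)^{-\theta}.
\end{equation}

Let $\cQ$ be the class of holomorphic functions $G$ which are symmetric in the $w$'s and in the $u$'s, and which satisfy
$(\theta\partial_{w_r}+\partial_{u_s})G=0$ on $w_r=u_s$. For germs, only the conditions belonging to hyperplanes through
the base point are imposed. The class is an algebra, and contains $\mu(f)$ and $e^{\mu(f)}$ for holomorphic $f$, as well as $F$ and $\Pi^2$.

\begin{lemma}\label{Q}
For every $\theta\ne0$ the operator $\cH$ preserves $\cQ$. If $G\in\cQ$ on the polydisc of radius $\varrho$ about $y$, then
\begin{equation}\label{cauchy}
|\cH^mG(y)|\le(CDm/\varrho)^{2m}\sup|G|,
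\end{equation}
with $C$ locally bounded in $\theta$.
\end{lemma}

\pf Clearly $\cH G$ is holomorphic and symmetric. Fix a mixed pair $(w,u)$ and put
$\mathsf n=\theta\partial_w+\partial_u$, so that $\mathsf nG=(w-u)G_1$ with $G_1$ holomorphic. We check that $\mathsf n\cH G=0$ at a
generic point of $w=u$, splitting $\cH$ into three parts.

The part internal to the pair is $\Lambda+\mathsf n/(\theta(w-u))$, where
$\Lambda=-\frac12\partial_w^2+\frac1{2\theta}\partial_u^2$. It contributes
$\Lambda((w-u)G_1)+\theta^{-1}\mathsf nG_1=(w-u)\Lambda G_1$.
The other terms which differentiate $w$ or $u$ form a vector field $\varphi(w)\partial_w+\varphi(u)\partial_u$. On $w=u$ this is tangent to the
hyperplane, and its commutator with $\mathsf n$ is a multiple of $\mathsf n$.
The remaining terms depend on $w,u$ only through expressions $(y_\alpha-w)^{-1}-\theta(y_\alpha-u)^{-1}$, which $\mathsf n$ annihilates on $w=u$.
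So all three contributions vanish.

For (\ref{cauchy}), shrink the radius by $\varrho/m$ at each application of $\cH$. A derivative costs $Cm/\varrho$ by Cauchy's estimate.
A division by $y_\alpha-y_{\alpha'}$ with holomorphic quotient costs the same, by the maximum principle in $y_\alpha$.
\epf

\subsection{An integral formula}
The weight $K$ is not integrable across $w_r=u_s$, and the contours needed for $w$ and $u$ must cross. We therefore pass from $\cH$ to $\cH_0$.
The device is the nilpotency used by Berest and Chalykh \cite{BC23} to construct shift operators, and we include a proof for the present case. Define
$$
T_0=1,\qquad T_{m+1}=\cH_0T_m-T_m\cH .
$$

\begin{lemma}\label{nil}
We have $T_{M+1}=0$. Moreover, for any $z$, with $Q=\frac12\sum_\alpha m_\alpha(y_\alpha-z)^2$,
\begin{equation}\label{weyl}
e^{Q}\sum_{m=0}^M\frac{(-1)^m}{m!}T_m=\frac{(-1)^M}{M!}T_M\,e^{Q}.
\end{equation}
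\end{lemma}

\pf Since $\cH-\cH_0$ has order one, $T_m$ has order at most $m$. It has rational coefficients and is homogeneous of degree $-2m$.
We claim that the principal symbol of the operator $T_m\Pi^2$ is a polynomial.

Near a generic point of a mixed hyperplane, $\Pi^2$ times any germ lies in $\cQ$, and $\cH_0$ is regular. By Lemma \ref{Q},
$T_m\Pi^2$ maps holomorphic germs to holomorphic germs, so its coefficients have no pole there.

Near a generic point of $t:=w_r-w_{r'}=0$, let $\mathsf s$ be the reflection $t\mapsto-t$, and let
$\nabla=\partial_t+(\theta t)^{-1}(1-\mathsf s)$ be the rank one Dunkl operator. On even functions, both $\cH$ and $\cH_0$ are polynomials in $\nabla$
and the tangential derivatives, with holomorphic coefficients. The relation
$[\nabla,f]=\partial_tf+(\theta t)^{-1}(f-f\circ\mathsf s)\mathsf s$ shows that the same is true of their products. As $\nabla^j$ acts on even functions
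with leading term $\partial_t^j$, the principal symbol has no pole at $t=0$. The hyperplanes $u_s=u_{s'}$ are treated in the same way.

This proves the claim. The symbol is homogeneous in $y$ of degree at most $2M-m$, and so $T_m=0$ for $m>2M$.

Now let $E=\sum(y_\alpha-z)\partial_\alpha$. We have $[Q,\cH]=E-(\cH Q)$ and $[Q,\cH_0]=E-(\cH_0Q)$, where the constants satisfy
$(\cH Q)-(\cH_0Q)=M$. Also $[E,T_m]=-2mT_m$. Induction then gives
$$
[Q,T_m]=m(M-m+1)T_{m-1}.
$$
Hence the last non-zero $T_m$ is $T_M$. Expanding $e^{-Q}T_Me^Q$ in iterated commutators gives (\ref{weyl}).
\epf

Let $Z_p$ and $Z_q'$ be the integrals of $\prod e^{-t_r^2/2}\prod|t_r-t_{r'}|^{2/\theta}$ over $\mathbb R^p$ and of
$\prod e^{-\theta t_s^2/2}\prod|t_s-t_{s'}|^{2\theta}$ over $\mathbb R^q$. Mehta's integral (see \cite{Fo10}) states that
\begin{equation}\label{mehta}
Z_p=p!\,(2\pi)^{p/2}\prod_{j=1}^p\frac{\Gamma(j/\theta)}{\Gamma(1/\theta)} .
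\end{equation}

\begin{prop}\label{exact}
Let $\theta>0$, $\im z>0$ and $S_z(y)=\log P_a(y)+\frac12(y-z)^2$. Then
\begin{equation}\label{int}
\E\,P_X(z)^{p-\theta q}=\frac1{Z_pZ_q'}\int_{(z+i\mathbb R)^p}\int_{(z+\mathbb R)^q}
|K_0|\,\frac{\cH^M}{M!}e^{\mu(S_z)}\,\prod_sdu_s\prod_r\frac{dw_r}{i}.
\end{equation}
\end{prop}

\pf Let $[\,\cdot\,]_t$ be the normalized average over these lines with weight $|K_0|e^{Q/t}$. For symmetric holomorphic $G$ with derivatives of
polynomial growth, integration by parts gives $\partial_t[G]_t=[\cH_0G]_t$. Put
$\mathcal D_t=\sum_{m\le M}(-t)^mT_m/m!$. By Lemma \ref{nil}, $\partial_t\mathcal D_t=\mathcal D_t\cH-\cH_0\mathcal D_t$.
Together with (\ref{dual}), this shows that $f(t,a)=[\mathcal D_tF]_t$ satisfies
$$
\partial_tf=\cL f,\qquad f(0,a)=P_a(z)^n .
$$
The function $f$ is smooth and symmetric in $a$, and its derivatives grow polynomially, by the argument for (\ref{cauchy}).
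So $f(1-t,X(t))$ is a martingale, and $\E P_X(z)^n=f(1,a)$. Now apply (\ref{weyl}), noting that $e^QF=e^{\mu(S_z)}$. Finally,
$(-1)^MT_M-\cH^M$ is a sum of terms with $\cH_0$ on the left, and these integrate to zero against $|K_0|$.
\epf

For $p=0$ or $q=0$, (\ref{int}) is a duality of Desrosiers \cite{De09}.

\subsection{Gaussian averages}
Take $z=0$, so that $Q=\mu_2/2$. For polynomials $f\in\cQ$ put $\cG[f]=(e^{\cH}f)(0)$. On polynomials in the power sums,
$\cH$ is the second order operator determined by
\begin{equation}\label{rule}
\begin{split}
\cH\mu_l&=-\frac l{2\theta}\sum_{i=0}^{l-2}\mu_i\mu_{l-2-i}+\frac{l(l-1)}2\Big(\frac1\theta-1\Big)\mu_{l-2},\\
\cH(\mu_l\mu_{l'})&=\mu_l\cH\mu_{l'}+\mu_{l'}\cH\mu_l-ll'\mu_{l+l'-2}.
\end{split}
\end{equation}
Thus $\cG[\mu_{l_1}\cdots\mu_{l_m}]$ depends on $p,q$ only through $\mu_0=n$, and is a polynomial in $n$ of degree at most $m+\frac12\sum l_i$.

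Algebraic identities for $\cG$ are most easily proved when $\theta<0$. All masses are then positive, and we may integrate over the disjoint
vertical lines $\re y_\alpha=\alpha$, on which $K$ has no singularity. For $f$ homogeneous of degree $l$, integration by parts gives
$l\int Ke^Qf=2\int Ke^Q\cH f$. Hence
\begin{equation}\label{G}
\int Ke^Qf=\cG[f]\int Ke^Q .
\end{equation}
In the same way, the average of a symmetric polynomial $f$ with weight $K_0e^Q$ is $(e^{\cH_0}f)(0)$. This last formula also holds
for $\theta>0$, with weight $|K_0|e^Q$ on the lines of Proposition \ref{exact}.

For $\theta<0$, the integral $\int K_0e^Q$ is non-zero outside a countable set of $\theta$. Indeed, after rescaling the $u$'s it is the product of an entire function
of $1/\theta$ and an entire function of $\theta$, neither of which vanishes at the origin.

The next evaluation is a deformed Mehta integral of the kind obtained in \cite{FHV13} from the Dotsenko--Fateev formula. We give a direct proof.

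\begin{lemma}\label{c}
The constant $c_{p,q}=\cH^M\Pi^2/M!$ equals $\prod_{r=1}^p\prod_{s=1}^q(s-r/\theta)$. For $\theta<0$,
$\int K_0e^Q=c_{p,q}\int Ke^Q$.
\end{lemma}

\pf By Lemma \ref{Q}, $\cH^M\Pi^2$ is a polynomial of degree zero, and the second statement is (\ref{G}) with $f=\Pi^2$.
For the first it suffices to take $\theta<0$ generic.

Let $h_D(n)=\cG[\det(\mu_{i+j})_{0\le i,j<D}]$, a polynomial of degree at most
$D(D+1)/2$. Only the quadratic term in $\cH\mu_l$ contributes at this degree. It replaces $\mu_l$ by $n$ times the $l$th moment of a
semi-circle law of formal variance $-n/\theta$. The Hankel determinants of the standard semi-circle law equal $1$, so the leading coefficient
is $(-\theta)^{-D(D-1)/2}$. The determinant vanishes identically when there are fewer than $D$ variables. This supplies all the zeros, and
$$
h_D(n)=(-\theta)^{-D(D-1)/2}\prod_{i,j\ge0,\ i+j<D}(n-i+\theta j).
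$$
With exactly $D$ variables the determinant is $\prod m_\alpha\prod(y_\alpha-y_{\alpha'})^2$. This is $\Pi^2$ times the corresponding determinants
for the $w$'s alone and for the $u$'s alone. So (\ref{G}) gives
$$
h_{p+q}(p-\theta q)=c_{p,q}\,h_p(p)\,h_q(-\theta q).
$$
The factors on the left are $r-\theta s$ with $r\le p$, $s\le q$, $r+s\ge1$. Those with $s\le0$ make up $h_p(p)$, and those with $r\le0$ make up $h_q(-\theta q)$.
What remains is the stated product.
\epf

\section{Asymptotic expansions at the indices $n=p-\theta q$}
From now on $L=\log N$, $N$ is large, $|a_j|\le N^\kappa$ and $R\ge\frac12L^{400}$. The positive constants $C,c$ depend only on $\kappa$ and on a compact
interval in $(0,\infty)$ containing $\theta$.

\subsection{Estimates at the saddle points}
Put $d_j=\omega-a_j$. Since $v>0$ we have $\sum|d_j|^{-2}=1$. Then $S''(\omega)=1-\sum d_j^{-2}$ gives
$$
\re S''(\omega)=2v^2\sum|d_j|^{-4},\qquad \im S''(\omega)=2v\sum|d_j|^{-4}\,\re d_j .
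$$
In particular $\re\tau>0$, $R\le8v^2\le8N$ and $\frac12\le|\tau|\le N$. For $l\ge4$ we have $v^l\sum|d_j|^{-l}\le R/8$. For $l=3$, the inequality
$\big|d_j^{-3}-|d_j|^{-4}\re d_j\big|\le3v|d_j|^{-4}$ gives $v^3|\sum d_j^{-3}|\le R/2$. Thus for every source
\begin{equation}\label{taylor}
|S^{(l)}(\omega)|\,v^l/l!\le R\qquad(l\ge2).
\end{equation}
Since $|\tau|^{1/2}=2v/\sqrt R$, it follows that for $|\epsilon\eta|\le\sqrt R/4$,
\begin{equation}\label{Vb}
|V(\eta)|+|\eta V'(\eta)|\le C|\epsilon||\eta|^3R^{-1/2},\qquad |\chi(\eta,\eta')|\le(|\eta|+|\eta'|)R^{-1/2}.
\end{equation}

\begin{lemma}\label{bounds}
The coefficient $B_{k,j}(n)$ is a polynomial in $n$ of degree at most $5j$. For $j\ge1$, $|n|\le1$ and $m=0,1,2$,
\begin{equation}\label{Bb}
|\partial_x^mB_{k,j}(n)|\le\big(C(j+k)\big)^{15j}R^{-j}(v/R)^m .
\end{equation}
For $m=1,2$, the $m$th derivatives in $x$ of $\log\tau$ and $\log R$ are $O((v/R)^m)$.
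\end{lemma}

\pf The coefficient of $\epsilon^{2j}$ inside the average (\ref{B}) is a combination of products of at most $2j$ power sums of the $\eta_r$
(counting the zeroth), of total degree at most $6j$. The first claim follows from (\ref{rule}).

Let $n$ be an integer in $[k,k+5j]$, and let $|\eta|$ be the Euclidean norm of all the variables. By (\ref{Vb}), the quantity being averaged is bounded by $C$ for
$|\epsilon|\le c\sqrt R\,(n+1)^{-2}(1+|\eta|)^{-3}$. The variable $|\eta|^2$ is chi-squared with $O(n^2)$ degrees of freedom. So Cauchy's estimate gives
$|B_{k,j}(n)|\le(C(j+k))^{10j}R^{-j}$. Lagrange interpolation from these $5j+1$ integers gives (\ref{Bb}) for $m=0$.

By (\ref{taylor}), $S''$ changes by a small relative amount on $|y-\omega|\le cv$. Hence $\omega(x)$, and by reflection $\bar\omega(x)$, continue analytically to a
disc about $x$ of radius $cR/v$, moving by a small fraction of $v$. The bounds (\ref{Vb}) persist on this disc with other constants.
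Cauchy's estimate in $x$ gives the remaining claims.
\epf

\subsection{The contribution of each saddle point}
Near $\bar\omega$ define $S$ by reflection, so that $e^S$ is the same entire function near both $\omega$ and $\bar\omega$. In the $k$th saddle point of (\ref{int}),
$k$ of the $w$'s lie at $\bar\omega$, and all the other variables lie at $\omega$. We write these lower and upper variables as
$$
y=\bar\omega+\epsilon\sqrt{\bar\tau}\,\eta'\qquad\mbox{and}\qquad y=\omega+\epsilon\sqrt\tau\,\eta,
$$
and mark quantities formed from the $\eta'$ or the $\eta$ alone by $-$ or $+$. Define
\begin{equation}\label{g}
g_k=e^{\mu^+(V)+\mu^-(\bar V)}\prod(1+\epsilon\chi)^{2/\theta}\cdot
e^{-\mu(S)/\epsilon^2}\frac{\cH^M}{M!}e^{\mu(S)/\epsilon^2},
\end{equation}
where the product is over pairs of an upper and a lower $w$, and $\cH$ acts in $y$. By Lemma \ref{Q}, the factor after the dot is a polynomial
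of degree at most $2M$ in $\epsilon^{-2}$, with coefficients holomorphic in $y$. So $g_k$ is a Laurent series in $\epsilon$ whose coefficients are
polynomials, symmetric in each of the three groups of variables. Let $\langle\,\cdot\,\rangle_0$ be the average with weight $|K_0^+K_0^-|e^{Q^++Q^-}$.
In this average the scaled $w$'s are imaginary and the scaled $u$'s are real.

\begin{lemma}\label{formal}
As formal series in $\epsilon$,
$$
\langle g_k\rangle_0=(\epsilon^2\tau)^{-(p-k)q}(2v)^{-2kq}\prod_{r=p-k+1}^p\prod_{s=1}^q\Big(\frac r\theta-s\Big)
\sum_{j\ge0}B_{k,j}(p-\theta q)\,\epsilon^{2j}.
$$
\end{lemma}

\pf With $S$ held fixed, each coefficient on either side is a Laurent polynomial in $\theta$. So we may take $\theta<0$ generic, and compute the averages
on the disjoint vertical lines of Section 3.3. After expansion in $\epsilon$, every integrand below is $K_0^+K_0^-e^{Q^++Q^-}$ times a rational function with no pole
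on these lines. We may therefore integrate by parts coefficient by coefficient.

Put $G=e^{\mu(S)/\epsilon^2}$. Up to normalization, $\langle g_k\rangle_0$ is
$\int K_0\cH^MG/M!$. By (\ref{H}), $\cH$ is symmetric with respect to $K$, so
$$
\int K_0\frac{\cH^MG}{M!}=\int K\,\Pi^2\,\frac{\cH^MG}{M!}=\int K\,\frac{\cH^M\Pi^2}{M!}\,G=c_{p,q}\int K_0\Pi^{-2}G .
$$
Now
$$
\Pi^2=(\epsilon^2\tau)^{(p-k)q}(2iv)^{2kq}(\Pi^+)^2\prod(1+\epsilon\chi)^2,
$$
with the product over pairs of a $u$ and a lower $w$. We are left to integrate
$$
\exp\Big(\mu^+(V)+\mu^-(\bar V)+\frac2\theta\sum_{\alpha\ {\rm upper}}\ \sum_{s=1}^k m_\alpha\log\big(1+\epsilon\chi(\eta_\alpha,\eta_s')\big)\Big)
$$
against $K^+K_0^-e^{Q^++Q^-}$. This is the same expression in the power sums as appears in (\ref{B}), with $\mu_0^+=n-k$.
By (\ref{G}) and (\ref{rule}), its normalized average is $\sum_jB_{k,j}(n)\epsilon^{2j}$. By Lemma \ref{c}, changing the normalization from $K_0^+$ to $K^+$
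gives a factor $1/c_{p-k,q}$. The same lemma evaluates $(-1)^{kq}c_{p,q}/c_{p-k,q}$ as the stated double product.
\epf

\subsection{Steepest descent in growing dimension}
Put $J=\lceil L^{22}\rceil$, $d(n)=n+n(n-1)/\theta$ and
$$
C_k(n)=\prod_{j=1}^k\frac{\Gamma(j/\theta)}{\Gamma((n-j+1)/\theta)} .
$$
Define the following entire function of $n$:
\begin{equation}\label{T}
\cT(n,x)=\tau^{d(n)/2}\sum_{0\le k\le L^{10}}C_k(n)\Big(\frac{4v^2}\tau\Big)^{kn/\theta}
\frac{e^{-2\pi ik\cN}}{R^{k^2/\theta}}\sum_{j=0}^JB_{k,j}(n).
\end{equation}

\begin{prop}\label{sd}
If $p,q\ge1$, $p+q\le L^{10}$ and $n=p-\theta q$, then
$$
\big|e^{-nU(x)}\E P_X(x)^n-\cT(n,x)\big|\le e^{-L^{21}} .
$$
\end{prop}

\pf Call a factor harmless if it is at most $e^{CL^{21}}$. This covers $N^{CD^2}$, and also $Z_p^{\pm1}$ and $(Z_q')^{\pm1}$.

{\it Contours.} Consider the two segments $y=\omega+\sqrt\tau\,\eta$, $|\eta|\le c\sqrt R$, with $\eta$ imaginary and with $\eta$ real.
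For small $c$ they lie within $v/4$ of $\omega$. By (\ref{Vb}) at $\epsilon=1$, on these segments
$$
|S(y)-S(\omega)-\eta^2/2|\le|\eta|^2/4,\qquad |\sqrt\tau\,S'(y)-\eta|\le|\eta|/2 .
$$
Next, $\im S'(y)=\im y\,(1-\sum|y-a_j|^{-2})$. So on each vertical line in the upper half plane, $\re S$ increases up to the graph of $b$ and decreases
above it. Along the graph $S'$ is real and has the sign of $\re(y-\omega)$, so there $\re S$ increases away from $\omega$.

Since $|\arg\sqrt\tau|<\pi/4$, we have $\im S'>0$ at the top of the imaginary segment and $\im S'<0$ at its bottom. Continue this segment vertically
up to infinity and vertically down to the real axis, and add the mirror image. This is the $w$ contour. From each end of the real segment move
vertically to the graph of $b$, and then follow the graph away from $\omega$. This is the $u$ contour. It stays at distance at least $1$ from every $a_j$.

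Call the parts of the segments with $|\eta|\le L^{12}$, and their mirror image on the $w$ contour, the windows. Outside them,
\begin{equation}\label{gain}
\re(S(w)-S(\omega))\le-L^{24}/4,\qquad \re(S(u)-S(\omega))\ge L^{24}/4 .
\end{equation}
For $|y|\ge N^{\kappa+1}$ the quadratic term of $S$ dominates, and $L^{24}$ may be replaced by $|y|^2$. Inside that disc both contours have length at most $N^C$.
This follows from Crofton's formula, because the graph of $b$ lies in an algebraic curve of degree at most $2N+1$.

Order the $w$'s and the $u$'s along their lines in (\ref{int}), so that $|K_0|=K_0$. Then deform the lines into the new contours, through simple curves along which $\im w$ and $\re u$
are non-decreasing. The branches in $K_0$ remain principal, and the boundaries of the ordered region contribute nothing since $K_0$ vanishes on them.
After the deformation we can let $z\to x$.

{\it Outside the windows.} Apply (\ref{cauchy}) with $\varrho=(N+\max|y_\alpha-x|)^{-1}$. For a variable at distance at least $1$ from the $a_j$,
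$|e^S|$ varies by a bounded factor over its disc. For a variable $w$ with $|\im w|<1$ we bound $|e^S|$ on its disc by $C|e^{S(\re w+2i)}|$, and
$\re w+2i$ lies on the vertical part of the contour. By (\ref{gain}), the region where some variable is outside the windows contributes at most a
harmless factor times $e^{-cL^{24}}|e^{nU}|$.

{\it Inside the windows.} The configurations with $k$ lower variables contribute
\begin{equation}\label{sector}
\binom pk\frac{Z_kZ_{p-k}}{Z_p}\,\tau^{(d(p-k)+d(-\theta q))/2}\,\bar\tau^{d(k)/2}\,(2v)^{2k(p-k)/\theta}\,
e^{(n-k)U+k\bar U}\,\big\langle g_k|_{\epsilon=1}\,{\bf 1}_{\rm windows}\big\rangle_0 .
\end{equation}
The prefactor is a harmless multiple of $|e^{nU}|$. Within $v/2$ of the saddle points we have $|S'|\le C\sqrt N$, by (\ref{taylor}).
So (\ref{cauchy}), with $\varrho=1/N$ and $|\epsilon|=1$, shows that the polynomial in $\epsilon^{-2}$ in (\ref{g}) has harmless coefficients.
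By (\ref{Vb}), $\epsilon^{4M}g_k$ is then holomorphic in $\epsilon$ and harmless on the disc
$$
|\epsilon|\le\epsilon_0(\eta):=c\sqrt R\,D^{-2}(1+|\eta|)^{-3},
$$
where $|\eta|$ is again the norm of all the variables.

In the windows $\epsilon_0\ge2$. Truncating $g_k$ after the power $\epsilon^{2J-2(p-k)q}$ therefore changes its value at $\epsilon=1$ by a harmless factor times $2^{-2J}$.
For all $\eta$, Cauchy's estimate bounds the truncated series by a harmless factor times $(1+|\eta|)^{CJ}$. Under $\langle\,\cdot\,\rangle_0$, the variable
$-2(Q^++Q^-)$ is chi-squared with $O(L^{20})$ degrees of freedom. So removing the indicator function costs at most $e^{CJ\log L-cL^{24}}$.
We may thus replace the average in (\ref{sector}) by the series of Lemma \ref{formal}, cut off at $j=J$.

{\it The constants.} By (\ref{mehta}),
$$
\binom pk\frac{Z_kZ_{p-k}}{Z_p}\prod_{r=p-k+1}^p\prod_{s=1}^q\Big(\frac r\theta-s\Big)=C_k(n).
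$$
Also $d(p-k)+d(-\theta q)-2(p-k)q=d(n-k)$. The $k$th contribution becomes
$$
C_k(n)\,\tau^{d(n-k)/2}\,\bar\tau^{d(k)/2}\,(2v)^{2k(n-k)/\theta}\,e^{(n-k)U+k\bar U}\sum_{j\le J}B_{k,j}(n).
$$
Since $d(n-k)=d(n)+d(-k)-2nk/\theta$ and $\im U=\pi\int_x^\infty\sigma$, this is $e^{nU}$ times the $k$th term of (\ref{T}).
The terms of (\ref{T}) with $k>p$ vanish, because $C_k(n)$ then contains the factor $1/\Gamma(-q)$. The total error is $O(e^{-cL^{22}})|e^{nU}|$.
\epf

\section{Asymptotic expansion of the density}
\subsection{A bound for small complex $n$}
Interpolation requires a bound on a disc about $n=0$. We obtain it by the method of characteristics, as in \cite{HL19}.

\begin{lemma}\label{conc}
For $|n|\le L^{-4}$ we have $|e^{-nU(x)}\E P_X(x)^n|\le C$.
\end{lemma}

\pf Put $Y=\log P_X(x+iN^{-1/2})-U(x+iN^{-1/2})$. By (\ref{shift}) and $|U'|\le\sqrt N$, it suffices to show that $\E e^{|Y|/L^4}\le C$. We first prove, for a large constant $C_1$, that
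\begin{equation}\label{tail}
\Pr(|Y|>CrL^3)\le e^{-cr^2}\qquad\mbox{for}\quad L\le r\le N/(2C_1L^2).
\end{equation}

The function $h\mapsto h|\im U'(x+ih)|$ increases from $0$ to $N$. Choose $h$ so that it equals $C_1rL^2$. Then $N^{-1/2}\le h\le N^{\kappa+1}$. Put
$$
\zeta=U'(x+ih),\qquad v_0=|\im\zeta|,\qquad z_t=\omega(x+ih)+t\zeta,\qquad h_t=\im z_t=h+(1-t)v_0 .
$$
Thus $z_1=x+ih$ and $h_0/h\le N+1$. Let $\Delta_t=W_{X(t)}(z_t)-\zeta$, so that $\Delta_0=0$. With $W=W_{X(t)}$ evaluated at $z_t$, It\^o's formula and (\ref{LlogP}) give
$$
d\Delta=-\Delta W'dt+\tfrac12(\theta^{-1}-1)W''dt+\theta^{-1/2}\sum_i(z_t-X_i)^{-2}dB_i .
$$
Stop the process when $|\Delta|$ reaches $v_0/L$. Until then
\begin{equation}\label{ward}
\sum_i|z_t-X_i|^{-2}=|\im W|/h_t\le(1+L^{-1})v_0/h_t .
\end{equation}
As $v_0\,dt=-dh_t$, the second term integrates to $O(1/h_t)$, and the martingale has quadratic variation $O(1/h_t^2)$. Apply the exponential martingale inequality on each of the
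$O(L)$ dyadic ranges of $h_t$. Outside probability $e^{-cr^2}$, these two terms together are then at most $r/h_t$ at all times. Gronwall's inequality and (\ref{ward}) yield
$$
|\Delta_t|\le\frac r{h_t}+2\int_0^t\frac r{h_s}\,\frac{v_0}{h_s}\Big(\frac{h_s}{h_t}\Big)^{1+1/L}ds\le\frac{C_2rL}{h_t},
$$
with $C_2$ an absolute constant. For $C_1\ge2C_2$ this is at most $v_0/(2L)$, so the process is not stopped.

Next, $Y_t=\log P_{X(t)}(z_t)-\log P_a(z_0)-t\zeta^2/2$ satisfies
$$
dY_t=-\tfrac12\Delta^2dt+\tfrac12(\theta^{-1}-1)W'dt-\theta^{-1/2}\sum_i(z_t-X_i)^{-1}dB_i .
$$
The two drift terms integrate to $O(r)$ and $O(L)$, and the stopped quadratic variation is $O(L)$. So $|Y_1|\le CrL$ outside probability $e^{-cr^2}$.
By (\ref{U}), $Y_1=\log P_X(x+ih)-U(x+ih)$.

The Cauchy transform $W$ of any positive measure on the real line satisfies
$$
|W(x+ih')-W(x+ih)|\le(h/h')\,|\im W(x+ih)|\qquad(0<h'\le h).
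$$
Apply this to $W_X$ and to $U'$, and integrate over $N^{-1/2}\le h'\le h$. We obtain
$|Y-Y_1|\le h|\Delta_1|+Chv_0L\le CrL^3$, which proves (\ref{tail}).

It remains to treat the exceptional event for the largest $r$, whose probability is at most $e^{-cN^2/L^4}$. Always $|Y|\le CNL+N\log(1+|X|)$.
Moreover $\theta|X(t)|^2$ is a squared Bessel process of dimension $O(N^2)$, so that $\E(1+|X|)^m\le N^{Cm}$ for $1\le m\le N$. Hence $\E e^{2|Y|/L^4}\le e^{CN}$,
and the Cauchy--Schwarz inequality shows that this event contributes $o(1)$.
\epf

\subsection{The replica limit}
We can now prove Theorem \ref{main}. By Dirichlet's approximation theorem there are positive integers $p_0$ and $q_0\le L^7$ such that
$\delta=p_0-\theta q_0$ satisfies $|\delta|\le L^{-7}$. Suppose first that $|\delta|\ge e^{-L^2}$, and put
$$
f(n)=e^{-nU(x)}\E P_X(x)^n-\cT(n,x).
$$

On $|n|\le L^{-4}$, Stirling's formula gives $|C_k(n)|\le(Ck)^{k^2/\theta}$ for $k\ge1$. The factors $\tau^{d(n)/2}$ and $(4v^2/\tau)^{n/\theta}$ are bounded there.
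In the ranges of summation in (\ref{T}) we have
\begin{equation}\label{geom}
Ck/R\le R^{-1/2},\qquad \big(C(j+k)\big)^{15}/R\le\tfrac12,
\end{equation}
since $15\cdot22<400$. So $\cT$ is bounded on this disc by Lemma \ref{bounds}, and $|f|\le C$ there by Lemma \ref{conc}.

Let $\ell=\lceil L^2\rceil$. We have $f(0)=0$, since $C_k(0)=0$ for $k\ge1$ and $B_{0,j}(0)=0$ for $j\ge1$. Proposition \ref{sd} with $(p,q)=(mp_0,mq_0)$ gives
$|f(m\delta)|\le e^{-L^{21}}$ for $1\le m\le\ell$. These points lie in $|n|\le L^{-4}/10$. The residue theorem gives
$$
f'(0)=\sum_{m=1}^\ell(-1)^{m-1}\binom\ell m\frac{f(m\delta)}{m\delta}
+\frac1{2\pi i}\oint_{|n|=L^{-4}}\frac{f(n)}{n^2}\prod_{m=1}^\ell\frac{m\delta}{m\delta-n}\,dn .
$$
Therefore
\begin{equation}\label{long}
|\Phi(x)-U(x)-\partial_n\cT(0,x)|=|f'(0)|\le2^\ell e^{L^2-L^{21}}+CL^49^{-\ell}\le e^{-L^2}.
\end{equation}

If $R(x)\ge L^{400}$, then (\ref{long}) also holds at $x+e^{-L^2/2}$. The second $x$-derivative of $\Phi-U-\partial_n\cT(0,\cdot)$ is at most $N^C$, by (\ref{shift}) and Lemma \ref{bounds}.
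A difference quotient shows that its first derivative is at most $N^Ce^{-L^2/2}$. Both errors are smaller than any power of $1/N$, and hence of $1/R$.

Now $\frac12d'(0)=\frac12-\frac1\beta$ and $C_k'(0)=-A_k/k$. So $U+\partial_n\cT(0,x)$ is the series (\ref{mainexp}), extended to $k\le L^{10}$ and $j\le J$.
By (\ref{Bb}) and (\ref{geom}), the terms with $2k^2/\beta+j\ge\nu$ sum to $O(R^{-\nu})$. Since $\cN'=O(\sigma)$, their $x$-derivatives sum to $O(\sigma R^{-\nu})$.
This proves the theorem when $|\delta|\ge e^{-L^2}$, with constants locally uniform in $\theta$.

Finally suppose that $|\delta|<e^{-L^2}$. The case just treated applies to $\theta'=\theta+2e^{-L^2}/q_0$. Drive the two processes (\ref{dbm}) by the same Brownian motions,
and let $\xi=\sqrt\theta\,X^\theta$ and $\xi'=\sqrt{\theta'}\,X^{\theta'}$. Writing $\xi_{ji}=\xi_j-\xi_i$, we have for almost every time
$$
\frac12\frac d{dt}|\xi-\xi'|^2=\sum_{i<j}(\xi_{ji}-\xi_{ji}')\Big(\frac\theta{\xi_{ji}}-\frac{\theta'}{\xi_{ji}'}\Big)
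\le\binom N2\big(\sqrt\theta-\sqrt{\theta'}\big)^2 .
$$
By (\ref{shift}), $\Phi(x)$ and $\Phi'(x)$ change by at most $N^Ce^{-L^2}$ on passing from $\theta'$ to $\theta$. The same is true of any fixed term of (\ref{mainexp}) and of its derivative,
because $B_{k,j}$ is a polynomial in $1/\theta$ and the other factors are explicit. This completes the proof of Theorem \ref{main}.
\epf

\section{Consequences}
\subsection{The bulk expansion near the edge}
With no source, put $x=2\sqrt N\lambda$. Then $\omega=\sqrt Ne^{i\arccos\lambda}$, and
$$
R=8N(1-\lambda^2)^{3/2},\qquad
\cN=N\int_\lambda^1\rho_{\rm W}+\Big(\frac1\beta-\frac12\Big)\frac{\arcsin\lambda}\pi .
$$
By (\ref{mainexp}) and (\ref{B01}), the non-oscillatory part of the normalized density $2N^{-1/2}\rho(x)$ begins
$$
\rho_{\rm W}(\lambda)-\frac{\gamma-1}{2\pi N\sqrt{1-\lambda^2}}
+\frac{1-\gamma+\gamma^2+4(1-\gamma)^2\lambda^2}{16\pi N^2(1-\lambda^2)^{5/2}},\qquad\gamma=\frac2\beta .
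$$
The $k$th harmonic begins with $2\rho_{\rm W}A_kR^{-2k^2/\beta}\cos2\pi k\cN$. For even $\beta$ these are the harmonics found in \cite{DF06}, whose formula is
thus correct for all $\beta>0$. For $\beta=1,2,4$ these terms agree with the Gaussian formulas in \cite{FFG06}, with one exception. The term proportional to
$(-1)^N/N$ given there for the GSE does not occur, in agreement with \cite{KB02}.

In the edge variable $\lambda=1+\xi/(2N^{2/3})$ we have $R\sim8|\xi|^{3/2}$. The matching studied in \cite{GFF05,FFG06} substitutes this variable formally into the bulk
series. Theorem \ref{main} shows that, for every $\beta$, the substituted series is a true asymptotic expansion of the density as soon as $-\xi\ge(\log N)^{267}$.
It does not by itself identify the coefficients of the expansion at fixed $\xi$.

\subsection{Delta functions at edges and cusps}
The argument for the delta functions in \cite{FFG06} was left incomplete because the bulk expansion could not be integrated up to the edge region. Theorem \ref{main}
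provides this integral. Wherever $R\ge(\log N)^{400}$,
\begin{equation}\label{excess}
\int_x^\infty(\rho-\sigma)\,dy=-\Big(\frac1\beta-\frac12\Big)\frac{\arg\tau(x)}\pi+O\big(R^{-1}+R^{-2/\beta}\big).
\end{equation}

Suppose that the numbers $a_j/\sqrt N$ have a fixed distribution with finitely many atoms, and let $x_+$ be the largest point of the support of $\sigma$. There $\omega$ has a
square root branch point. On approach from the left, $\arg\tau\to-\pi/2$ and $R\asymp N^{1/4}(x_+-x)^{3/2}$. Hence
$$
\int_x^\infty(\rho-\sigma)\,dy\to\frac12\Big(\frac1\beta-\frac12\Big)\qquad\mbox{if}\quad
N^{-1/6}(\log N)^{267}\le x_+-x=o(\sqrt N).
$$
So the delta function has the same mass as in (\ref{smooth}), whatever the atoms, and this mass has accumulated within a polylogarithmic multiple of the edge scale.
The value agrees with the result of \cite{Ni26} for the limiting Airy$_\beta$ process.

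A source can also create a cusp. Let half of the $a_j$ equal $\sqrt N$ and half equal $-\sqrt N$. Then $x=\omega^3/(\omega^2-N)$. As $x/\sqrt N\to0^\pm$ we have
$\arg\tau\to\pm\pi/3$ and $R\sim9N^{1/3}|x|^{4/3}$. By (\ref{excess}),
$$
\int_{-x}^x(\rho-\sigma)\,dy\to\frac23\Big(\frac1\beta-\frac12\Big)\qquad\mbox{if}\quad
N^{-1/4}(\log N)^{300}\le x=o(\sqrt N).
$$
In both cases the mass is $(1/\beta-1/2)(1-1/m)$, where $m$ is the local degree of $y+W_a(y)$ at the branch point.

\subsection{Relaxation of Dyson's Brownian motion}
The process (\ref{dbm}) at time $t$ is $\sqrt t$ times the ensemble with source $a/\sqrt t$. If $\sigma_t$ is the corresponding free convolution, then
$R=4\pi^2t\sigma_t^2/|\tau|$. Apart from the factor $4\pi^2/|\tau|$, this is the time measured in units of the squared local spacing, which is the time scale for local
equilibrium predicted by Dyson \cite{Dy62}. Since $A_1=-\Gamma(1+2/\beta)$ never vanishes, the oscillatory part of the density has relative amplitude of exact order
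$R^{-2/\beta}$ throughout the range of Theorem \ref{main}.

For an example, start from the lattice $a_j=j$, $|j|\le(N-1)/2$, with $N$ odd. Take $|x|\le1$ and $(\log N)^{400}\le t=o(N)$. Then $W_a(y)\to-i\pi$ for $|y|\asymp\im y\asymp t$,
so that $\sigma_t\to1$, $\tau\to1$ and $\cN=N/2-x+o(1)$. For every $\beta>0$ the leading oscillation of the density at time $t$ is therefore
$$
\frac{2\,\Gamma(1+2/\beta)}{(4\pi^2t)^{2/\beta}}\,\big(\cos2\pi x+o(1)\big).
$$

\begin{thebibliography}{99}

\bibitem{As26} T.~Assiotis, ``BKT transition for ${\sf Sine}_\beta$,'' arXiv:2610.13484.

\bibitem{BC23} Yu.~Berest and O.~Chalykh, ``Deformed Calogero--Moser operators and ideals of rational Cherednik
algebras,'' {\em Comm. Math. Phys.} {\bf 400}, 133--178 (2023).

\bibitem{Bi97} P.~Biane, ``On the free convolution with a semi-circular distribution,''
{\em Indiana Univ. Math. J.} {\bf 46}, 705--718 (1997).

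\bibitem{CL97} E.~C\'epa and D.~L\'epingle, ``Diffusing particles with electrostatic repulsion,''
{\em Probab. Theory Relat. Fields} {\bf 107}, 429--449 (1997).

\bibitem{CMNN26} R.~Chhaibi, P.-L.~M\'eliot, J.~Najnudel and A.~Nikeghbali, ``Fisher--Hartwig asymptotics and critical
moments for the circular beta ensemble,'' arXiv:2611.02205.

\bibitem{De09} P.~Desrosiers, ``Duality in random matrix ensembles for all $\beta$,''
{\em Nucl. Phys. B} {\bf 817}, 224--251 (2009).

\bibitem{DF06} P.~Desrosiers and P.J.~Forrester, ``Hermite and Laguerre $\beta$-ensembles: asymptotic corrections to the
eigenvalue density,'' {\em Nucl. Phys. B} {\bf 743}, 307--332 (2006).

\bibitem{DL15} P.~Desrosiers and D.-Z.~Liu, ``Selberg integrals, super hypergeometric functions and applications to
$\beta$-ensembles of random matrices,'' arXiv:1109.4659.

\bibitem{Dy62} F.J.~Dyson, ``A Brownian-motion model for the eigenvalues of a random matrix,''
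{\em J. Math. Phys.} {\bf 3}, 1191--1198 (1962).

\bibitem{FHV13} M.V.~Feigin, M.A.~Halln\"as and A.P.~Veselov, ``Baker--Akhiezer functions and generalised
Macdonald--Mehta integrals,'' {\em J. Math. Phys.} {\bf 54}, 052106 (2013).

\bibitem{Fo10} P.J.~Forrester, {\em Log-gases and random matrices}, Princeton University Press, 2010.

\bibitem{FFG06} P.J.~Forrester, N.E.~Frankel and T.M.~Garoni, ``Asymptotic form of the density profile for Gaussian and
Laguerre random matrix ensembles with orthogonal and symplectic symmetry,'' {\em J. Math. Phys.} {\bf 47}, 023301 (2006).

\bibitem{FRS26} P.J.~Forrester, A.A.~Rahman and B.-J.~Shen, ``Edge density expansions for the classical Gaussian and
Laguerre ensembles,'' arXiv:2603.22974.

\bibitem{GK01} D.M.~Gangardt and A.~Kamenev, ``Replica treatment of the Calogero--Sutherland model,''
{\em Nucl. Phys. B} {\bf 610}, 578--594 (2001).

\bibitem{GFF05} T.M.~Garoni, P.J.~Forrester and N.E.~Frankel, ``Asymptotic corrections to the eigenvalue density of the
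GUE and LUE,'' {\em J. Math. Phys.} {\bf 46}, 103301 (2005).

\bibitem{HL19} J.~Huang and B.~Landon, ``Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for
general $\beta$ and potentials,'' {\em Probab. Theory Relat. Fields} {\bf 175}, 209--253 (2019).

\bibitem{Jo98} K.~Johansson, ``On fluctuations of eigenvalues of random Hermitian matrices,''
{\em Duke Math. J.} {\bf 91}, 151--204 (1998).

\bibitem{KB02} F.~Kalisch and D.~Braak, ``Exact density of states for finite Gaussian random matrix ensembles via
supersymmetry,'' {\em J. Phys. A} {\bf 35}, 9957--9969 (2002).

\bibitem{KM99} A.~Kamenev and M.~M\'ezard, ``Wigner--Dyson statistics from the replica method,''
{\em J. Phys. A} {\bf 32}, 4373--4388 (1999).

\bibitem{LSY19} B.~Landon, P.~Sosoe and H.-T.~Yau, ``Fixed energy universality of Dyson Brownian motion,''
{\em Adv. Math.} {\bf 346}, 1137--1332 (2019).

\bibitem{Ni26} A.~Nikeghbali, ``Independent random variables, individual eigenvalues and spacings in beta ensembles,''
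arXiv:2612.45702.

\bibitem{Pa72} L.A.~Pastur, ``On the spectrum of random matrices,'' {\em Theor. Math. Phys.} {\bf 10}, 67--74 (1972).

\bibitem{SV04} A.N.~Sergeev and A.P.~Veselov, ``Deformed quantum Calogero--Moser problems and Lie superalgebras,''
{\em Comm. Math. Phys.} {\bf 245}, 249--278 (2004).

\bibitem{VZ85} J.J.M.~Verbaarschot and M.R.~Zirnbauer, ``Critique of the replica trick,''
{\em J. Phys. A} {\bf 18}, 1093--1109 (1985).

\bibitem{Zi99} M.R.~Zirnbauer, ``Another critique of the replica trick,'' arXiv:cond-mat/9903338.

\end{thebibliography}

\end{document}
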